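\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\opt}{\operatorname{opt}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Farthest insertion in Euclidean space and \\ in general metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the farthest insertion heuristic for the traveling salesman
problem is a constant factor approximation in Euclidean space, with a constant
independent of the dimension. We also construct $n$-point metric spaces on
which it loses a factor $\Omega(\log n/\log\log n)$, for every starting point
and every way of breaking ties. This decides, in both settings, whether the
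$O(\log n)$ bound of Rosenkrantz, Stearns and Lewis~\cite{rsl} can be replaced
by a constant.
\end{abstract}

\section{Farthest insertion, convexity, and tour length}

Farthest insertion builds a tour of a finite metric space $(P,d)$ as follows.
It starts with the tour consisting of a single point. At each step it selects
a point $x$ whose distance to the set of points already visited is largest. It
then replaces an edge $vw$ of the current tour by $vx$ and $xw$, choosing the
edge which minimizes the \emph{cost} $d(v,x)+d(x,w)-d(v,w)$. A \emph{run} is an
execution of this procedure with any starting point and any resolution of ties.
We write $|T|$ for the length of a tour $T$ and $\opt(P)$ for the length of a
shortest tour.

Rosenkrantz, Stearns and Lewis~\cite{rsl} proved in 1977 that inserting $n$
points in any order gives a tour of length at most
$(\lceil\log_2 n\rceil+1)\opt(P)$. They obtained the factor $2$ for the nearest
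and cheapest selection rules, but no constant for the farthest rule, which did
better in their experiments. Azar~\cite{azar} and Bafna, Kalyanasundaram and
Pruhs~\cite{bkp} showed that an adversarial order can lose a factor
$\Omega(\log n/\log\log n)$ in the plane. For farthest insertion,
Hurkens~\cite{hurkens} gave the lower bounds $6.5$ for general metrics and
$2.43$ for the plane. To our knowledge, no unbounded lower bound and no
$o(\log n)$ upper bound was known in either case. It turns out that the two
cases have opposite answers.

\begin{theorem}\label{thm:upper}
There is a universal constant $C$ such that every run of farthest insertion on
a finite subset $P$ of a Hilbert space produces a tour of length at most
$C\opt(P)$.
\end{theorem}

Our method resembles that by which Lee and Naor~\cite{ln}, following~\cite{laakso,nr},
bound the distortion of the diamond graphs. Uniform convexity controls the
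sideways deviation of a path by the gain from one scale to the next, and these
gains cancel when summed over all scales. The same mechanism lies behind the
traveling salesman theorem of Jones~\cite{jones}, Okikiolu~\cite{okikiolu} and
Schul~\cite{schul}, which we quote in order to handle the short edges of the
tour. (The converse half of that theorem builds a curve by a procedure
resembling farthest insertion, but is free to choose and add edges.) The new
step concerns the long edges. For these we apply the summation to the
\emph{output} $T$ of the heuristic, and obtain an inequality of the form
$|T|\le O(\opt(P))+\frac12|T|$.

The next theorem shows that some geometric assumption is needed. Its examples,
like the diamond graphs, arise from repeatedly replacing every edge by a path.

\begin{theorem}\label{thm:lower}
There are universal constants $c,C>0$ such that for every odd $m\ge3$ and every
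$n\ge m^{Cm}$ there is an $n$-point metric space $P$ on which every run of
farthest insertion produces a tour of length at least $cm\opt(P)$.
\end{theorem}

\begin{corollary}
The worst approximation ratio of farthest insertion on $n$-point metric spaces
is $\Omega(\log n/\log\log n)$ and $O(\log n)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:lower} with the largest odd $m$ for which $m^{Cm}\le n$.
The upper bound is that of~\cite{rsl}.
\end{proof}

\noindent
We do not know whether the factor $\log\log n$ can be removed, and we have not
tried to estimate the constant in Theorem~\ref{thm:upper}.

\section{Proof of the upper bound}

Throughout, $\lesssim$ hides a universal constant and $[a,b]$ denotes a
segment. We start from uniform convexity in the following form.

\begin{lemma}\label{lem:convex}
Consider a path of length $s$ from $a$ to $b$ in a Hilbert space, and let $y$
be its point at arclength $ts$, where $0\le t\le1$. Then
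$$\|y-(1-t)a-tb\|^2\le \tfrac14\left(s^2-\|a-b\|^2\right).$$
\end{lemma}

\begin{proof}
In the weighted parallelogram law
$$\|y-(1-t)a-tb\|^2+t(1-t)\|a-b\|^2=(1-t)\|y-a\|^2+t\|y-b\|^2,$$
the right side is at most $t(1-t)s^2$.
\end{proof}

We regard a closed polygon as a map $\tau$ defined on a circle. An \emph{arc}
is an interval $I$ of this circle, so two arcs may be disjoint although their
images meet. Put $\diam I=\diam\tau(I)$, and let $\omega(I)$ be the largest
distance from a point of $\tau(I)$ to the segment joining the images of the
ends of $I$. The next lemma sums Lemma~\ref{lem:convex} over all scales. It is
a variant of estimates in~\cite{okikiolu,schul}, and we include a short proof.

\begin{lemma}\label{lem:sum}
Let $\tau$ be a closed polygon of length $|\tau|$ in a Hilbert space, and let
$\mathcal I$ be a finite family of arcs of positive diameter, with repetitions
allowed. Let $\mathcal I_k$ consist of those with $2^{-k-1}<\diam I\le 2^{-k}$.
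If, for each $k$, no point is interior to more than $M$ members of
$\mathcal I_k$, then
$$\sum_{I\in\mathcal I}\frac{\omega(I)^2}{\diam I}\lesssim M|\tau|.$$
\end{lemma}

\begin{proof}
Each $\mathcal I_k$ splits into $2M$ families of arcs with disjoint interiors.
So we may assume that the members of each $\mathcal I_k$ have disjoint
interiors.

Put $\tau_k=\tau$ for large $k$. Obtain $\tau_k$ from $\tau_{k+1}$ by replacing
each path $\tau_{k+1}|_I$, $I\in\mathcal I_k$, by its chord, traversed in
proportion to the arclength of the path. Let $\Delta(I)$ be the length saved
and let $\mu(I)=\max_I\|\tau_k-\tau_{k+1}\|$. The lengths of the intermediate
curves cancel, so $\sum_I\Delta(I)\le|\tau|$.

By downward induction, $\|\tau_k-\tau\|_\infty\le2^{1-k}$. Hence for
$I\in\mathcal I_k$ the set $\tau_{k+1}(I)$ has diameter at most
$D=3\cdot2^{-k}$. Thus $\mu(I)\le D$, while Lemma~\ref{lem:convex} gives
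$\mu(I)^2\le\frac14\Delta(I)(2D+\Delta(I))$. Together these imply
$\mu(I)^2\le 3\cdot2^{-k}\Delta(I)$.

Since $\tau_k(I)$ is the segment joining its ends,
$$\omega(I)\le2\max_I\|\tau-\tau_k\|\le
2\sum_{l\ge k}\max\{\mu(I'):I'\in\mathcal I_l,\
\operatorname{int}I'\cap I\ne\emptyset\},$$
where an empty maximum is $0$. For $l\ge k$, the interior of an arc
$I'\in\mathcal I_l$ meets at most two members of $\mathcal I_k$, because for
$l>k$ it cannot contain one. By Cauchy--Schwarz,
$$\sum_{I\in\mathcal I_k}2^k\omega(I)^2\lesssim
2^k\sum_{l\ge k}2^{(l-k)/2}\sum_{I'\in\mathcal I_l}\mu(I')^2\lesssim
\sum_{l\ge k}2^{-(l-k)/2}\sum_{I'\in\mathcal I_l}\Delta(I').$$
Now sum over $k$.
\end{proof}

A \emph{$\delta$-net} of $P$ is a subset whose mutual distances exceed $\delta$
and which comes within distance $\delta$ of every point of $P$. The one outside
result that we need is due to Schul~\cite{schul}; see also~\cite{bm} for a
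corrected and more general treatment.

\begin{theorem}[Schul]\label{thm:schul}
For every sufficiently large $A$ there is a constant $C_A$ with the following
property. Let $P$ be a finite subset of a Hilbert space lying on a curve of
length $L$, and let $X_k\subseteq X_{k+1}$ be $2^{-k}$-nets of $P$. Let $w(x,k)$
be the least half-width of a tube around a line which contains
$P\cap B(x,A2^{-k})$. Then $\sum_k\sum_{x\in X_k}2^kw(x,k)^2\le C_AL$.
\end{theorem}

Now fix a run on $P$, with output $T$, and put $L=\opt(P)$. We view $T$ as a
closed polygon with a fixed orientation. Fix also a large constant $R\ge1000$,
and write $C_R$ for constants that depend only on $R$.

Let $r(x)$ be the distance from $x$ to the points selected before it, with
$r=\infty$ for the starting point, and let $c(x)$ be the cost of inserting $x$.
Then $|T|=\sum c(x)$ and $c(x)\le2r(x)$. The selection rule makes $r$
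non-increasing along the run. Hence the sets $X_k=\{x:r(x)>2^{-k}\}$ are initial
segments of the run and are nested $2^{-k}$-nets of $P$.

A point $x\in X_k\setminus X_{k-1}$ has \emph{level} $k$. For such a point put
$\delta_x=2^{-k}$, so that $c(x)\le4\delta_x$, and choose $u_x\in X_{k-1}$ with
$\|u_x-x\|\le2\delta_x$. Let $T_x$ be the tour just before $x$ is inserted. Its
vertex set lies between $X_{k-1}$ and $X_k$, and it visits its vertices in the
same cyclic order as $T$. By Theorem~\ref{thm:schul} there are lines
$\ell_x\ni x$ and numbers $\beta_x$ such that $P\cap B(x,3R\delta_x)$ lies within
distance $\beta_x\delta_x$ of $\ell_x$, and
\begin{equation}\label{eq:beta}
\sum_x\delta_x\beta_x^2\le C_RL.
\end{equation}
Call $x$ \emph{exceptional} if $\beta_x>1/10$ or $10R\delta_x\ge\diam P$. The
second condition involves $O(\log R)$ nonempty levels, and $|X_k|2^{-k}\le L$
whenever $|X_k|\ge2$. With~\eqref{eq:beta}, this shows that the exceptional
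points have total cost at most $C_RL$.

Let $x$ be a non-exceptional point of level $k$. We drop the subscript $x$ when
convenient. Let $e$ be the unit vector along $\ell_x$ with
$\langle x-u,e\rangle>0$. A point $z$ is \emph{ahead} of $x$ if
$\langle z-x,e\rangle>0$, and \emph{behind} $x$ if $\langle z-x,e\rangle<0$.
Since $X_k$ is $\delta$-separated,
\begin{equation}\label{eq:angle}
\text{for }v\in X_k\cap B(x,3R\delta),\ v\ne x,\text{ the vector }v-x
\text{ is within angle }2\beta\text{ of }\pm e.
\end{equation}
If $vw$ is an edge of $T_x$ and $\psi$ is the angle between $x-v$ and $w-x$,
then $\|w-v\|\ge\|w-x\|+\|x-v\|\cos\psi$. Since $x$ is inserted in the cheapest
edge,
\begin{equation}\label{eq:cost}
c(x)\le\|x-v\|\,\psi^2/2.
\end{equation}

Since $\diam P>10R\delta$, some point of $X_{k-1}$ is at distance more than
$2R\delta$ from $u$. Let $W_x$ be the maximal open arc of $T$ around the vertex
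$u$ which stays in the open ball of radius $2R\delta$ about $u$. Call $x$
\emph{covered} if some vertex on $W_x$ belongs to $X_{k-1}$ and is ahead of
$x$. Otherwise call $x$ \emph{exposed}.

For exposed $x$, follow $T$ from $u$ in each of the two directions. Let $y^\pm$
be the first point at distance $R\delta$ from $u$, and let $b^\pm$ be the first
vertex of $T_x$ at or after $y^\pm$. Let $I_x$ be the arc of $T$ from $b^-$
through $u$ to $b^+$. The next lemma is where the farthest selection rule is
essential.

\begin{lemma}\label{lem:overlap}
For each $k$, no point is interior to more than $8$ of the arcs $I_x$, where $x$
ranges over the exposed points of level $k$.
\end{lemma}

\begin{proof}
Fix such an $x$. Let $U$ be the set of vertices from $X_{k-1}$ in the interior
of $I_x$. They are vertices of $T_x$, so they lie strictly between $y^-$ and
$y^+$. Suppose that $x'$ is exposed, has level $k$, and satisfies $u_{x'}\in U$.
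The open arc from $y^-$ to $y^+$ is then contained in $W_{x'}$, so all of $U$ is
behind $x'$. By~\eqref{eq:angle} for $x'$, any two points of $U$ subtend an
angle of at most $0.4$ at $x'$.

On the other hand, $U\cup\{x'\}\subseteq X_k\cap B(x,3R\delta)$. The difference
of two distinct points of the latter set is within angle $\arcsin(1/5)$ of
$\pm e$, and their $e$-coordinates differ by more than $0.9\delta$. So the
$e$-coordinate of $x'$ is not between those of two points of $U$, although it is
within $2\delta$ of one of them. This leaves at most two possibilities for $x'$
on each side. Hence the interior of $I_x$ contains $u_{x'}$ for at most four
points $x'$.

Now fix a point $t$, and consider those $x$ for which $t$ is interior to $I_x$
and comes at or after $u_x$ on this arc. The arc whose $u_x$ is farthest back
contains all the other points $u_{x'}$ in its interior, so there are at most
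four such $x$. The other direction is symmetric.
\end{proof}

For exposed $x$, let $h_x$ be the maximum of $\dist(u,[y^-,y^+])$ and of the
distances $\dist(z,[u,b^\pm])$, where $z$ ranges over the arc of $T$ from $u$ to
$y^\pm$ with the same sign.

\begin{lemma}\label{lem:h}
$\displaystyle\sum_{x\ \mathrm{exposed}}\frac{h_x^2}{R\delta_x}\lesssim|T|$, with
a constant independent of $R$.
\end{lemma}

\begin{proof}
The arc from $y^-$ to $y^+$ lies in $I_x$ and has diameter between $R\delta$ and
$2R\delta$. So Lemmas~\ref{lem:sum} and~\ref{lem:overlap} bound the contribution
of $\dist(u,[y^-,y^+])$.

Fix a sign and write $b=b^\pm$. For $j=0,1,\dots$, let $z_j$ be the first point
at distance $2^jR\delta$ from $u$ on the arc from $u$ to $b$. At the first index
$J$ for which there is no such point, put $z_J=b$ and stop. Let $I_{x,j}$ be the
arc from $u$ to $z_j$. Its diameter is between $2^{j-1}R\delta$ and
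$2^{j+1}R\delta$. For fixed $j$, the arcs $I_{x,j}$ with diameter in a given
dyadic range come from at most four levels. Lemmas~\ref{lem:sum}
and~\ref{lem:overlap} therefore give
\begin{equation}\label{eq:j}
\sum_x\frac{\omega(I_{x,j})^2}{R\delta_x}\lesssim2^j|T|,
\end{equation}
where the sum is over those $x$ for which $I_{x,j}$ is defined.

Let $1\le j\le J$. If $p\in[u,z_{j-1}]$ and $\|p-u\|\le R\delta$, then scaling
about $u$ shows that
$$\dist(p,[u,z_j])\le2^{1-j}\dist(z_{j-1},[u,z_j])\le2^{1-j}\omega(I_{x,j}).$$
Also, passing to the nearest point of $[u,z_j]$ does not increase the distance
to $u$. So by projecting a point $z$ of $I_{x,0}$ successively onto
$[u,z_0],\dots,[u,z_J]$, we get
$$\dist(z,[u,b])\le\sum_{j=0}^J2^{1-j}\omega(I_{x,j}).$$
The lemma follows from~\eqref{eq:j} and Minkowski's inequality, since
$\sum_j2^{-j}2^{j/2}<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
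The exceptional points have already been accounted for.

Suppose that $x$ is covered. The vertices of $T_x$ on $W_x$ are consecutive in
$T_x$, and they include $u$, which is behind $x$, as well as a point ahead of
$x$. So $T_x$ has an edge $vw$ within distance $2R\delta$ of $u$, with $v$ behind
$x$ and $w$ ahead. By~\eqref{eq:angle} and~\eqref{eq:cost},
$c(x)\lesssim R\delta\beta^2$. By~\eqref{eq:beta}, the covered points cost at
most $C_RL$ in total.

Next consider the exposed $x$ for which $y^+$ or $y^-$ is interior to an edge
$E$ of $T$ with $|E|>R\delta_x$. Such an edge lies in $I_x$, so by
Lemma~\ref{lem:overlap} it arises from at most $8$ points of each level. These
points therefore cost at most
$$\sum_{E\in T}\ \sum_{k:\,2^{-k}<|E|/R}8\cdot4\cdot2^{-k}\le\frac{64}{R}|T|.$$

For each remaining exposed $x$, put $\phi=h_x/(R\delta)$. We claim that
\begin{equation}\label{eq:claim}
c(x)\lesssim R^{2/3}\delta\,(\beta^2+\phi^2).
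\end{equation}
If $\phi\ge R^{-1/3}$, this follows from $c(x)\le4\delta$. So assume that
$\phi<R^{-1/3}\le1/10$.

Each of $y^\pm$ is a convex combination of points of $P\cap B(x,3R\delta)$, and
so lies within $\beta\delta$ of $\ell_x$, as does $u$. Hence each of the vectors
$y^\pm-u$ is within angle $\beta$ of $e$ or of $-e$. They cannot both be close to
$-e$, because $\dist(u,[y^-,y^+])\le R\delta/10$. Say that $y^+-u$ is close to
$e$, and put $b=b^+$. From $\dist(y^+,[u,b])\le\phi R\delta$ we get
$\|b-u\|\ge0.9R\delta$, and also that $b-u$ is within angle
$\beta+2\phi\le0.3$ of $e$. Thus $b$ is ahead of $x$. Moreover,
$$\dist(b,\ell_x)\le\beta\delta+(\beta+2\phi)\|b-u\|\lesssim(\beta+\phi)\|b-x\|,$$
so $b-x$ is within angle $O(\beta+\phi)$ of $e$.

Follow $T_x$ from $u$ to $b$ in the positive direction, and let $vw$ be the
first edge for which $w$ is ahead of $x$. Then $v$ lies on the arc from $u$ to
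$y^+$ and is behind $x$, while $w$ either lies on this arc or equals $b$. So the
angle between $x-v$ and $w-x$ is $O(\beta+\phi)$. Choose $p\in[u,b]$ with
$\|p-v\|\le h_x$. Since $v$ is behind $x$,
$$\tfrac12\|p-u\|\le\langle p-u,e\rangle\le2\delta+h_x.$$
It follows that $\|x-v\|\lesssim\delta+h_x\lesssim R^{2/3}\delta$,
and~\eqref{eq:cost} gives~\eqref{eq:claim}.

By Lemma~\ref{lem:h}, $\sum_xR^{2/3}\delta_x\phi_x^2\lesssim R^{-1/3}|T|$. Adding
up all the cases,
$$|T|\le C_RL+C_0R^{-1/3}|T|$$
with $C_0$ universal. It remains to take $R\ge(2C_0)^3$.
\end{proof}

\section{Proof of the lower bound}

We will make the tour wind $m$ times around a circle, and then refine the circle
so that the length of every winding grows by the same factor at each scale. Fix
an odd $m\ge3$ and put
$$\eta=\frac1{4m},\qquad\lambda=\frac{1+\eta}2,\qquad
\gamma=\frac{2\eta}{1-\eta}.$$
Note that $\gamma<1/m$ and $\sum_{j\ge1}\lambda^j=1+\gamma$. For $t\in\mathbb R$
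define
$$\rho(t)=\inf\Big\{\sum_j|n_j|\lambda^j:\ t=\sum_jn_j2^{-j}\Big\},$$
where the $n_j$, $j\in\Z$, are integers which vanish for all sufficiently
negative $j$. The function $\rho$ is even and subadditive, and
$\rho(t/2)=\lambda\rho(t)$. A nonzero digit with $j<0$ contributes at least
$1/\lambda>3/2$, and $\lambda^j\ge2^{-j}$ for $j\ge0$. Hence
\begin{equation}\label{eq:rho}
\rho(t)\ge\min\{|t|,3/2\},\qquad\text{and so}\qquad\rho(2^{-j})=\lambda^j.
\end{equation}

\begin{lemma}\label{lem:rho}
\begin{enumerate}
\item[(a)] If $t\in\frac1{2m}\Z\setminus\{0,\frac12,1\}$, then
$\rho(t)+\rho(1-t)\ge1+\gamma$.
\item[(b)] If $|s|<1/m$ and $k$ is a nonzero integer, then
$\rho(s)<\rho(1/m)\le\rho(k/m)$. Moreover, $1/m\le\rho(1/m)<2/m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $t\notin[0,1]$, inequality~\eqref{eq:rho} gives the lower bound $1+1/m$.
So let $0<t<1$. As $m$ is odd, $2^it\in\frac1{2m}\Z\setminus\Z$ for all $i\ge0$.
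Take expansions of $t$ and $1-t$ with digits $n_j$ and $n_j'$. We may assume that
these vanish for $j<0$. Put
$$y_i=\sum_{j\ge i}n_j2^{-j},\qquad y_i'=\sum_{j\ge i}n_j'2^{-j},\qquad
S_i=\sum_{j\ge i}(|n_j|+|n_j'|)2^{-j}.$$
Summation by parts gives
$$S:=\sum_j(|n_j|+|n_j'|)\lambda^j=S_0+\eta\sum_{i\ge1}(1+\eta)^{i-1}S_i.$$
We have $y_0+y_0'=1$. For $i\ge1$ we have $y_i\equiv t$ and $y_i'\equiv-t$ modulo
$2^{1-i}$, so if both are positive then $y_i+y_i'\ge2^{1-i}$. If they are
positive for every $i\ge1$, then $S\ge1+\eta\sum_{i\ge1}\lambda^{i-1}=1+\gamma$.

Otherwise, let $l\ge1$ be the first index at which one of them is not positive.
That one is at most $-2^{-l}/m$. Because of the negative digits which this
requires, $S_i\ge y_i+y_i'+2^{1-l}/m$ for $0\le i<l$. Therefore
$$S\ge1+\eta\sum_{i=1}^{l-1}\lambda^{i-1}+(1+\eta)^{l-1}\frac{2^{1-l}}m
=1+\gamma(1-\lambda^{l-1})+\frac{\lambda^{l-1}}m\ge1+\gamma.$$

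(b) For $0\le t<1$ with binary digits $\epsilon_j$, put
$f(t)=\sum_{j\ge1}\epsilon_j\lambda^j$, so that $\rho(t)\le f(t)$. Let $t=k/m$
with $0<k<m$. The digits of $t$ and $1-t$ are complementary, so
$f(t)+f(1-t)=1+\gamma$, and (a) forces $\rho(t)=f(t)$. In particular,
$\rho(1/m)=1+\gamma-\rho(1-1/m)<2/m$.

Let $0\le s<t$, and let $i$ be the first position at which their digits differ.
The later digits of $t$ represent a number which is at least $2^{-i}/m$, so they
contribute at least $\lambda^i/m$ to $f(t)$. The later digits of $s$ contribute
at most $\lambda^i(1+\gamma)$ to $f(s)$. Hence
$\rho(t)-\rho(s)\ge\lambda^i(1/m-\gamma)>0$. The remaining assertions follow
from~\eqref{eq:rho}.
\end{proof}

Let $N=2^K$ satisfy $4m\le N<8m$. Equip the circle $\mathbb R/\frac Nm\Z$ with
the metric $d_0(x,y)=\inf_{k\in\Z}\rho(x-y+kN/m)$. Its diameter is less than $6$,
and so less than $N$. For $j\ge-K$ let $\Lambda_j$ be the image of
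$\frac{2^{-j}}m\Z$ in the circle, so that $|\Lambda_j|=N2^j$, and put
$r_j=\lambda^j\rho(1/m)$.

\begin{lemma}\label{lem:circle}
\begin{enumerate}
\item[(a)] Let $j>-K$. Distinct points of $\Lambda_j$ are at distance at least
$r_j$. The distance to $\Lambda_{j-1}$ equals $r_j$ at the points of
$\Lambda_j\setminus\Lambda_{j-1}$, and is less than $r_j$ at all other points.
\item[(b)] Let $j\ge0$, $a\in\Lambda_j$, $b=a+2^{-j}$ and
$x\in\Lambda_{j+1}\setminus\{a,b\}$. Then $d_0(a,b)=\lambda^j$. The quantity
$d_0(a,x)+d_0(x,b)-d_0(a,b)$ equals $\eta\lambda^j$ if $x=a+2^{-j-1}$, and is at
least $\gamma\lambda^j$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is Lemma~\ref{lem:rho}(b), rescaled. The circle has circumference at
least $4$, so~\eqref{eq:rho} gives $d_0(a,b)=\lambda^j$. At the midpoint the
quantity in (b) is then $2\lambda^{j+1}-\lambda^j=\eta\lambda^j$. For any other
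$x$, take real representatives $s$ of $x-a$ and $s'$ of $b-x$. If $s+s'=2^{-j}$,
apply Lemma~\ref{lem:rho}(a) with $t=2^js$. If not, then $|s|+|s'|\ge3$, and
$\rho(s)+\rho(s')\ge3/2\ge(1+\gamma)\lambda^j$.
\end{proof}

To start the windings we attach long hairs to the circle. Let $J\ge0$ and
$\Lambda_J\subseteq Z\subseteq\Lambda_{J+1}$. The space $Y$ consists of $Z$ and
new points $o,q_0,\dots,q_N$. For $x\in Z$ put $\pi(x)=x$ and $h(x)=g(x)=0$. For
the new points put
$$\pi(q_i)=\frac N{2m}+i,\qquad h(q_i)=3N(N+1-i),\qquad
g(q_0)=2N,\qquad g(q_i)=2i\ \ (i\ge1).$$
Since $m$ and $N$ are coprime, $\pi(q_0),\dots,\pi(q_{N-1})$ enumerate
$\Lambda_0$, and $\pi(q_N)=\pi(q_0)$. For distinct $y,z\ne o$ define
$$d(y,z)=h(y)+h(z)+d_0(\pi(y),\pi(z)),\qquad d(o,y)=6N^2+h(y)-g(y).$$
We have $|d(o,y)-d(o,z)|\le d(y,z)$ because $0\le g\le h$. Also
$d(y,z)<d(y,o)+d(o,z)$ and $d(y,q_0)<d(y,o)$. In particular, $d$ is a metric.

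\begin{lemma}\label{lem:run}
Every run on $Y$ which starts at $o$ produces a tour of length at least
$N(1+\eta)^J$. On the other hand, $\opt(Y)\lesssim N(1+\eta)^J/m+m^3$.
\end{lemma}

\begin{proof}
We first determine the order of selection. Distinct values of $h$ differ by at
least $3N$, which exceeds both $g$ and $d_0$. So the run begins with
$o,q_0,q_1,\dots,q_N$. The next point is the point of $Z$ farthest from
$\pi(q_N)=N/(2m)$. By Lemma~\ref{lem:circle}(a) with $j=1-K$ and translation
invariance, this is $0$, the only point of $\Lambda_{-K}$. From then on the hairs
play no role in the selection. By Lemma~\ref{lem:circle}(a), all of $\Lambda_j$
is selected before any point outside it, for each $j\le J$.

Suppose that the tour is $o,q_0,\dots,q_i$ with $1\le i<N$. Inserting $q_{i+1}$
in the edge $q_io$ costs $2h(q_{i+1})-1$, and inserting it in any other edge costs
at least $2h(q_{i+1})$. So we reach the tour $o,q_0,\dots,q_N$.

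Inserting $x\in Z$ in either of the edges $oq_0$, $q_No$ costs at least $2N$.
Inserting it in an edge $yz$ with $y,z\ne o$ costs
$$d_0(\pi(y),x)+d_0(x,\pi(z))-d_0(\pi(y),\pi(z)).$$
Call $yz$ \emph{degenerate} if $\pi(y)=\pi(z)$, and a \emph{$j$-edge at $a$} if
its ends project to $a\in\Lambda_j$ and $a+2^{-j}$. We claim that, for
$0\le j\le J$, once $\Lambda_j$ has been inserted the tour consists of $oq_0$,
$q_No$, some degenerate edges, and one $j$-edge at each $a\in\Lambda_j$.

The tour $o,q_0,\dots,q_N$ has one $0$-edge at each point of $\Lambda_0$. A point
$x\in\Lambda_0$ can be inserted at cost zero. By Lemma~\ref{lem:circle}(b), this
is possible only in an edge with an end projecting to $x$. Such an insertion adds
a degenerate edge and leaves the other projected edges unchanged. This proves the
claim for $j=0$.

Assume the claim for some $j<J$, and consider the insertion of a point
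$x\in\Lambda_{j+1}\setminus\Lambda_j$. As $m$ is odd, $x\mapsto x-2^{-j-1}$ is a
bijection from $\Lambda_{j+1}\setminus\Lambda_j$ onto $\Lambda_j$. Suppose
inductively that each earlier point $x'$ of this set has split the $j$-edge at
$x'-2^{-j-1}$ into two $(j+1)$-edges. Then the $j$-edge at $x-2^{-j-1}$ is still
present, and inserting $x$ there costs $\eta\lambda^j$. Every other choice is
strictly more expensive:
\begin{itemize}
\item The two edges at $o$ cost at least $2N$, and a degenerate edge costs at
least $2r_{j+1}\ge\lambda^j/m$.
\item Any other $j$-edge costs at least $\gamma\lambda^j$.
\item The ends of a $(j+1)$-edge project to points already inserted, and its
midpoint lies outside $\Lambda_{j+1}$. So by Lemma~\ref{lem:circle}(b) it costs
at least $\gamma\lambda^{j+1}=\frac{1+\eta}{1-\eta}\,\eta\lambda^j$.
\end{itemize}
This proves the claim. The $J$-edges have total length at least
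$N2^J\lambda^J=N(1+\eta)^J$, and later insertions do not shorten the tour.

Finally, going once around the circle visits $Z$ with length at most
$N2^{J+1}r_{J+1}\le\frac2mN(1+\eta)^{J+1}$. Each of the other $N+2$ points can be
added at cost $O(N^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $P$ be the union of two such spaces with the same $J$, glued at $o$, so that
distances between the two parts are measured through $o$. Let
$J\ge16m\ln m$, which ensures that $(1+\eta)^J\ge m^3$. By varying $J$ and the
two sets $Z$ we obtain every cardinality $n\ge m^{Cm}$. By Lemma~\ref{lem:run},
$\opt(P)\lesssim N(1+\eta)^J/m$.

Given a run on $P$, let $Y$ be a part for which $Y^\circ=Y\setminus\{o\}$ does not
contain the starting point. Call the points outside $Y^\circ$ \emph{foreign}. The
first point selected from $Y^\circ$ is $q_0$. After that, $q_0$ is closer to each
point of $Y^\circ$ than any foreign point is. Hence the points of $Y^\circ$ are
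selected as in a run on $Y$ started at $o$.

Once $q_0$ is present, the tour has a \emph{mixed} edge, joining a foreign point
to $Y^\circ$. Inserting a foreign point $z$ costs at most $2d(z,o)$ in a mixed
edge, and more than that in an edge inside $Y^\circ$. Inserting $y\in Y^\circ$
costs less than $2d(y,o)$ in a mixed edge, and at least $2d(y,o)$ in an edge
between foreign points. Moreover, its cost in a mixed edge is unchanged if the
foreign end is replaced by $o$. So the points of $Y^\circ$ stay consecutive on the
tour, and contracting the foreign points to $o$ gives a run on $Y$ started at $o$.
Contraction does not increase length, so by Lemma~\ref{lem:run} the tour of $P$
has length at least $N(1+\eta)^J\gtrsim m\opt(P)$.
\end{proof}

\end{document}
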